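\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dep}{depth}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Continua that are attractors of iterated function systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a continuum is homeomorphic to the attractor of finitely many contractions if and only if it is homeomorphic to a H\"older curve. We also prove Hata's conjecture that every Peano continuum is homeomorphic to the attractor of finitely many weak contractions. In both cases the maps are built from a tree whose boundary projects onto the continuum.
\end{abstract}

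\maketitle

\section{Introduction}

Let $X$ be a continuum, that is, a compact connected metrizable space. An iterated function system (IFS) with attractor $X$ is a finite family of maps $f_j:X\to X$ with $X=\bigcup_jf_j(X)$. Hata \cite{H} proved that a connected attractor of weak contractions is locally connected, so it is a Peano continuum, and he asked whether every Peano continuum is an attractor. For contractions in a prescribed metric the answer is negative \cite{Kw}. Banakh and Nowak \cite{BN} found an obstruction that survives a change of metric: a connected attractor of contractions is covered by polynomially many small connected sets, and some Peano continua have no metric with this property. This leaves the problem of deciding which continua are attractors of contractions.

For weak contractions no obstruction was found, and the assertion that there is none is known as Hata's conjecture. It has been verified for the example of Banakh and Nowak \cite{NS}, for Peano continua with a free arc \cite{D}, for those containing a self regenerating fractal with nonempty interior \cite{N}, and for those with uncountably many local cut points \cite{KV}. These are the strongest results known to us. Each needs a special piece of $X$ on which to build the maps.

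There is also a well developed passage from an IFS to a graph. Kaimanovich \cite{Ka} and Lau and Wang \cite{LW} realized self-similar sets as boundaries of hyperbolic graphs of cells. Wang \cite{W} extended this to overlapping systems. He joins cells on consecutive levels whenever they meet, whether or not they are nested, and he bounds the length of a minimal chain of cells by comparing measures. The result is a H\"older map from the boundary of the graph onto the attractor. Here we go in the opposite direction: we first build a graph over a continuum, and then obtain an IFS from the graph.

A map $f$ is a \emph{contraction} if its Lipschitz constant is less than $1$, and a \emph{weak contraction} if $d(f(x),f(y))<d(x,y)$ for $x\ne y$. Following \cite{BKNNS}, we call $X$ a \emph{Banach fractal} if, in some compatible metric, it is the attractor of an IFS of contractions. With weak contractions in place of contractions, we call it a \emph{topological fractal}.

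\begin{theorem}\label{main1}
For a continuum $X$ the following are equivalent.
\begin{enumerate}
\item[(i)] $X$ is a Banach fractal.
\item[(ii)] There are a compatible metric and $C,s>0$ such that, for each $\eps\in(0,1]$, $X$ is covered by at most $C\eps^{-s}$ connected sets of diameter at most $\eps$.
\item[(iii)] In some compatible metric, $X$ is a H\"older image of $[0,1]$.
\end{enumerate}
\end{theorem}

The implication (i)$\Rightarrow$(ii) is the observation of \cite{BN}. Banakh and Tuncali \cite{BT} showed that a metric continuum with the covering property in (ii) is a H\"older image of $[0,1]$; see also \cite{BV} for attractors. The new implication is (iii)$\Rightarrow$(i). It says that the obstruction of Banakh and Nowak is the only one.

\begin{theorem}\label{main2}
Every Peano continuum is a topological fractal. Thus a continuum is a topological fractal if and only if it is locally connected.
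\end{theorem}

As in \cite{D,N,KV}, our maps factor through a simpler space. We take for this space a tree $T$ together with its boundary, and map $X$ onto it by means of nested balls. The region left around each ball is covered by the boundary of a further tree, so $X$ is an image of the tree $T^+$ obtained by attaching a regular tree at every vertex of $T$. The main point is that $T$ can be chosen so that finitely many strongly contracted copies of $T$ cover the boundary of the larger tree $T^+$.

Section 2 contains two criteria for attractors and the facts on paths that we need. The tree $T$ is constructed in Section 3. In Section 4 we construct cut-off functions that have bounded variation along many paths, and in Section 5 we use them to place a tree in a continuum. Section 6 proves the theorems and closes with an example and two questions.

\section{Attractors and Paths}

We assume that $X$ has more than one point. Balls $B=B(z,r)$ are closed unless stated otherwise, and $\lambda B=B(z,\lambda r)$.

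\begin{lemma}\label{crit}
Let $(Y,\rho)$ be a compact metric space and $\varphi:(X,d)\to Y$ a continuous surjection. Let $g_1,\dots,g_q:Y\to X$ be continuous maps whose images cover $X$, and put $F_j=\varphi\circ g_j$.
\begin{enumerate}
\item[(a)] If for some $p\ge1$ and all $j,y,y'$,
\[
d(g_j(y),g_j(y'))+\rho(F_j(y),F_j(y'))^{1/p}\le\tfrac12\rho(y,y')^{1/p},
\]
then $X$ is a Banach fractal.
\item[(b)] If $\bigcap_nF_{j_1}\circ\cdots\circ F_{j_n}(Y)$ is a single point for every sequence $(j_n)$, then $X$ is a topological fractal.
\end{enumerate}
\end{lemma}

\begin{proof}
The images of the maps $f_j=g_j\circ\varphi$ cover $X$. In case (a) they are $\frac12$-Lipschitz for the compatible metric $d(x,y)+\rho(\varphi(x),\varphi(y))^{1/p}$.

For (b), write $F_w$ and $f_w$ for the compositions along a word $w$ of length $|w|$. By K\"onig's lemma, $\max_{|w|=n}\diam F_w(Y)\to0$. Since $f_{jw}(X)=g_j(F_w(Y))$, also $\max_{|w|=n}\diam f_w(X)\to0$. Now use the remetrization of \cite{BKNNS,MM}:
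\[
D(x,y)=\max_w\,(2-2^{-|w|})\,d(f_w(x),f_w(y)),
\]
where the empty word is included. This is a continuous metric with $D\ge d$, so it is compatible. If $D(f_j(x),f_j(y))$ is positive and is attained at $w$, it is strictly smaller than the term of $D(x,y)$ belonging to $wj$.
\end{proof}

For $p\ge1$, the \emph{$p$-variation} of a path $\alpha:[0,1]\to X$ is
\[
\|\alpha\|_p=\sup_{t_0<\dots<t_n}\Big(\sum_{i=1}^nd(\alpha(t_{i-1}),\alpha(t_i))^p\Big)^{1/p}.
\]
For real-valued paths we write $\Var$ for $\|\cdot\|_1$. The following facts are standard \cite[Chapter 5]{FV}. The $p$-variation bounds the diameter of the path and is lower semicontinuous under pointwise convergence. Under concatenation it is subadditive, while its $p$-th power is superadditive. If it is finite, then $\omega(t)=\|\alpha|_{[0,t]}\|_p^p$ is continuous and
\begin{equation}\label{omega}
d(\alpha(t),\alpha(t'))^p\le|\omega(t)-\omega(t')|.
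\end{equation}
By the Arzel\`a--Ascoli theorem, a sequence of paths of bounded $p$-variation therefore has, after reparametrization, a uniformly convergent subsequence.

We shall also \emph{erase the loops} of a path $\alpha$. By Zorn's lemma there is a minimal closed set $A\subset[0,1]$ containing $0$ and $1$ such that $\alpha$ has equal values at the two ends of each complementary interval. Make $\alpha$ constant on these intervals. By minimality the fibres of the new path are intervals, so its image is an arc or a point. The endpoints are unchanged, and neither $\|\alpha\|_p$ nor $\Var(u\circ\alpha)$, for any function $u$, increases.

We call $d$ \emph{$p$-geodesic} if any $x,y$ are joined by a path with $\|\alpha\|_p=d(x,y)$. Such a path is a \emph{segment}. It stays within distance $d(x,y)$ of both of its ends, so balls are connected. We treat two cases in parallel.
\begin{itemize}
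\item[(G)] $p=1$ and $d$ is $1$-geodesic.
\item[(H)] $d$ is $p$-geodesic, and there is a $\frac1p$-H\"older surjection $\gamma:[0,1]\to X$.
\end{itemize}
In case (H) the image $\mu$ of Lebesgue measure under $\gamma$ satisfies
\begin{equation}\label{lower}
\mu(B(x,r))\ge c\,r^p\qquad(x\in X,\ 0<r\le1)
\end{equation}
for some $c>0$. By the theorem of Bing \cite{Bi} and Moise \cite{Mo}, every Peano continuum has a compatible metric satisfying (G).

\begin{lemma}\label{pgeo}
A H\"older image of $[0,1]$ has a compatible metric satisfying {\rm(H)}.
\end{lemma}

\begin{proof}
Let $\gamma:[0,1]\to(X,d_0)$ be a $\frac1p$-H\"older surjection, $p\ge1$. Let $d(x,y)$ be the least $p$-variation, measured in $d_0$, of a path from $x$ to $y$. The minimum exists by compactness. Then $d$ is a metric, $d\ge d_0$, and $\gamma$ is $\frac1p$-H\"older for $d$. So $(X,d)$ is compact and $d$ is compatible. By superadditivity every path has the same $p$-variation in $d$ as in $d_0$. Hence $d$ is $p$-geodesic.
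\end{proof}

Continua with a free arc are dealt with directly. The first assertion below is Dumitru's theorem \cite{D}.

\begin{prop}\label{free}
Suppose that some arc in $X$ has nonempty interior. Then $X$ is a topological fractal in case {\rm(G)}, and a Banach fractal in case {\rm(H)}.
\end{prop}

\begin{proof}
There is an arc, which we identify with $[-1,2]$, such that $J=(-1,2)$ is open in $X$. Let $\varphi(t)=1-|2t-1|$ on $[0,1]\subset J$, and let $\varphi=0$ elsewhere on $X$. Take a surjective path $\gamma$, of finite $p$-variation in case (H). By uniform continuity, only finitely many components of $\gamma^{-1}(J)$ have images meeting $[0,1]$. On the closure of each, replace $\gamma$ by a path with the same ends and the same image that has at most three monotone pieces. Now $\Var(\varphi\circ\gamma)<\infty$. In case (H) we still have $\|\gamma\|_p<\infty$, because up to orientation and parametrization each monotone piece arises by erasing the loops of a part of the old path.

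Reparametrize $\g amma$ so that $\varphi\circ\gamma$ is Lipschitz and, in case (H), so that $\gamma$ is also $\frac1p$-H\"older; see \eqref{omega}. For large $q$, Lemma \ref{crit} applies with $Y=[0,1]$ and $g_j(y)=\gamma((j-1+y)/q)$.
\end{proof}

\section{Trees and Their Boundaries}

All trees are rooted and locally finite, and every vertex has a child. We write $o$ for the root, $|v|$ for the level of a vertex $v$, and $v^-$ for its parent. The edge $[v^-,v]$ has level $|v|$ and is an interval of length $2^{-|v|}$. The resulting path metric on a tree $T$ is denoted by $\rho$. The completion $\widehat T$ is a continuum. The \emph{boundary} $\partial T=\widehat T\setminus T$ is the set of rays from the root, and it is totally disconnected. For a path $\beta$ in $T$, we write $L(\beta)$ for its length when every edge is given length $1$ instead.

A \emph{morphism} of trees is a map $h$ of vertices such that $h(v)$ is always a child of $h(v^-)$ or equal to $h(v^-)$. We extend it linearly to the edges. If $|h(v)|\ge|v|+m$ for all $v$, then $h$ is $2^{-m}$-Lipschitz and extends to the completions. The tree in which every vertex has $N$ children is denoted by $U_N$.

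The first lemma is a counting argument of Kraft's type; compare \cite[Section 4]{BaK}.

\begin{lemma}\label{kraft}
Let $M$ be a positive integer, and let $\Gamma$ be a tree with at most $M^n$ vertices on level $n$ for every $n$. Then there is a level-preserving morphism from $U_{4M}$ onto $\Gamma$.
\end{lemma}

\begin{proof}
Put $b(v)=\sum_w(2M)^{|v|-|w|}$, summed over $v$ and its descendants. Then $1\le b(v)<\infty$ and $b(o)\le2$. Summing over the children $a$ of $v$,
\[
\sum_a\lceil b(a)\rceil\le2\sum_ab(a)=4M(b(v)-1).
\]
So if $v$ has at least $b(v)-1$ preimages, their children can be distributed among the children of $v$ in such a way that each $a$ receives at least $b(a)$ of them. The root has one preimage, and we continue level by level.
\end{proof}

Fix $N\ge2$. For a tree $T$, let $T^+$ be obtained by attaching at each vertex $v$ a new copy $U^v$ of $U_N$, whose root is identified with $v$.

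\begin{prop}\label{tree}
There is a tree $T$ with the following property. For every $m\ge1$ there are finitely many morphisms $H_j:T\to T^+$ such that $|H_j(v)|\ge|v|+m$ for all $v$, and $\partial T^+\subset\bigcup_jH_j(\widehat T)$.
\end{prop}

\begin{proof}
Let $S_0=U_N$ and $S_{k+1}=S_k^+$. Let $W$ consist of a ray $w_0,w_1,\dots$ with a copy of $S_k$ rooted at $w_k$ for each $k\ge0$. Then $W^+$ is a ray with $S_{k+1}$ rooted at $w_k$. Hence the subtree of $W$ below $w_1$ is isomorphic to $W^+$. Define a surjective morphism $W\to W^+$ by using this isomorphism below $w_1$, collapsing $[w_0,w_1]$ to $w_0$, and using the inclusion on $S_0$. It fixes $w_0$ and lowers each level by $0$ or $1$.

We have $\sum_{v\in S_k}t^{|v|}=(1-Nt)^{-k-1}$, and so
\[
\sum_{v\in W}t^{|v|}=\sum_{k\ge0}\frac{t^k}{(1-Nt)^{k+1}}=\frac1{1-(N+1)t}.
\]
By Lemma \ref{kraft} there is a level-preserving morphism $\chi$ from $Z=U_{4(N+1)}$ onto $W$.

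Let $T$ be $Z$ with a new copy of $W$ rooted at each vertex. Then $T^+$ is $Z$ with a copy of $W^+$ rooted at each vertex. Applying the above morphism to every copy of $W$, and the identity to $Z$, gives a surjective morphism $\sigma:T\to T^+$ with
\[
|v|-1\le|\sigma(v)|\le|v|.
\]

For each child $a$ of the root of $Z$, let $h_a$ be an isomorphism of $T$ onto its subtree below $a$. Let $\pi:T\to Z$ be a level-preserving retraction, obtained by folding each copy of $W$ onto a ray of $Z$. We regard $\chi$ as a map onto the copy of $W$ at the root. The morphisms $h_a$ and $\chi\circ\pi\circ h_a$ raise every level by exactly one, and their images contain every vertex of $T$ except the root. So the images of their compositions of length $m+1$ contain every vertex of level greater than $m$. Let the $H_j$ be these compositions followed by $\sigma$. The compact set $\bigcup_jH_j(\widehat T)$ contains every vertex of $T^+$ of level greater than $m$, and therefore contains $\partial T^+$.
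\end{proof}

\section{Cut-off Functions}

For a ball $B=B(z,r)$ and a continuous function $u:X\to[0,1]$, define the \emph{cost} of a path by
\[
c(\alpha)=\|\alpha\|_p/r+\Var(u\circ\alpha).
\]
We need many paths of small cost. When $p>1$, a function of the distance from $z$ may have infinite variation along segments. We use instead the dyadic construction from the Birkhoff--Kakutani metrization theorem, followed by a flattening.

\begin{lemma}\label{descent}
Let $d$ be $p$-geodesic and $B=B(z,r)$. There is a continuous $u:X\to[0,1]$, equal to $1$ on $B$ and to $0$ outside $2B$, with the following property. For every $x\in X$ and $n\ge1$, a path of cost at most $3\cdot2^{-n}$ joins $x$ to a point $y$ such that $u$ is constant on $B(y,4^{-2n-5}r)$.
\end{lemma}

\begin{proof}
We may assume $r=1$. Write $\mathcal N_k(A)=\{x:\dist(x,A)\le4^{-k}\}$. The \emph{order} $k(t)$ of a dyadic rational $t$ is the least $k\ge0$ with $2^kt\in\mathbb Z$. Put $A_0=B$, and for dyadic $t\in(0,1]$ of order $k$ put $A_t=\mathcal N_k(A_{t-2^{-k}})$. Then
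\begin{equation}\label{nest}
\mathcal N_n(A_t)\subset A_{t+2^{-n}}\qquad(t\in2^{-n}\mathbb Z\cap[0,1)).
\end{equation}
If $2^nt$ is even, this holds by definition. Otherwise $\mathcal N_n(A_t)\subset\mathcal N_{n-1}(A_{t-2^{-n}})$, and we use induction on $n$. In particular the sets $A_t$ increase with $t$. Let $\psi(x)=\inf\{t:x\in A_t\}$, with $\inf\emptyset=1$. Then $\psi=0$ on $B$ and $\psi=1$ outside $2B$, and \eqref{nest} gives
\begin{equation}\label{mod}
d(x,y)\le4^{-n}\quad\Longrightarrow\quad|\psi(x)-\psi(y)|\le2^{1-n}.
\end{equation}

Given $x$ and $n$, let $t=2^{-n}\lfloor2^n\psi(x)\rfloor$. We claim that there is a path $\alpha$ from $x$ to a point $y$ with $\psi(y)=t$, such that $\|\alpha\|_p\le4^{-n}$ and $\psi\circ\alpha$ is non-increasing. We may assume $\psi(x)>t$. Let $t_m$ be the least multiple of $2^{-m}$ that exceeds $\psi(x)$, where $m$ is so large that $t_m<t+2^{-n}$. Start at $x\in A_{t_m}$ and make one move for each
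\[
\tau=t_m,\ t_m-2^{-m},\ \dots,\ t+2^{-m}.
\]
The move follows a segment from the current point, which lies in $A_\tau$, towards a nearest point of $A_{\tau-2^{-k(\tau)}}$. It stops on first meeting $A_{\tau-2^{-m}}$.

This move stays in $A_\tau$ and has $p$-variation at most $4^{-k(\tau)}$. Along it we have $\tau-2^{-m}\le\psi\le\tau$. Indeed, the lower bound holds at the starting point by induction, before the stop by the stopping rule, and at the stop by continuity. The interval $(t,t+2^{-n})$ contains $2^{k-n-1}$ numbers of order $k$ for each $k>n$, and none of smaller order. So the resulting path $\alpha_m$ satisfies
\[
\|\alpha_m\|_p\le\sum_{k>n}2^{k-n-1}4^{-k}\le4^{-n}.
\]
It ends at a point where $\psi=t$, and $\psi\circ\alpha_m$ never exceeds an earlier value by more than $2^{-m}$. A subsequential limit of the reparametrized paths proves the claim.

Let $I$ be the union of the intervals $[t-4^{-k(t)-2},t+4^{-k(t)-2}]$ over all dyadic $t\in[0,1]$. The Lebesgue measure of $I\cap[0,1]$ is at most $3/16$. Hence
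\[
\theta(t)=\frac{|[t,1]\setminus I|}{|[0,1]\setminus I|}
\]
is $2$-Lipschitz. Put $u=\theta\circ\psi$. The path in the claim costs at most $4^{-n}+2\cdot2^{-n}$. By \eqref{mod}, $|\psi-t|\le4^{-n-2}$ on $B(y,4^{-2n-5})$. Since $k(t)\le n$, the function $u$ is constant there.
\end{proof}

The proof of the next lemma resembles the argument of \cite[Section 4]{W}: a comparison of measures bounds the number of cells, and hence the length of a minimal chain.

\begin{lemma}\label{balls}
Assume {\rm(G)} or {\rm(H)}, and let $s=4p$. There is a constant $C_0$ such that every nonempty open set $O\subset X$ contains $5B$ for arbitrarily small balls $B=B(z,r)$ that carry a continuous function $u:X\to[0,1]$ with these properties.
\begin{enumerate}
\item[(B1)] $u=1$ on $B$ and $u=0$ outside $2B$.
\item[(B2)] For each $\eps\in(0,1]$ there is a finite set $Z(\eps)\subset3B$ to which every point of $3B$ is joined by a path of cost less than $\eps$. In case {\rm(H)}, $\#Z(\eps)\le C_0\eps^{-s}$.
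\item[(B3)] Every point of $3B$ is joined to $z$ by a path in $4B$ of cost at most $C_0$. In case {\rm(G)}, $u$ is non-decreasing along this path.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (G), take $u(x)=\min\{1,\max\{0,2-d(x,z)/r\}\}$ and use segments.

Assume (H). Consider the balls $B(x,t)\subset O$ with $t\le t_0$, where $t_0\le1$ is as small as we wish. By \eqref{lower}, the ratio $\mu(B(x,t))/t^p$ has a positive infimum over these balls. Choose $B(z,t)$ for which the ratio is at most twice the infimum, and put $r=t/10$. For $y\in5B$ and $\eps\le1$ we get
\[
\mu(B(y,\eps r/2))\ge\tfrac12(\eps/20)^p\mu(B(z,t)).
\]
So a subset of $5B$ with mutual distances greater than $\eps r$ has at most $2(20/\eps)^p$ points.

Take $u$ from Lemma \ref{descent}. For $n\ge1$, fix a maximal subset of $5B$ with mutual distances greater than $4^{-2n-5}r$. It has $O(16^{pn})$ points. For $x\in3B$, the point $y$ of Lemma \ref{descent} lies in $5B$. It is joined to the fixed set by a segment on which $u$ is constant, so $x$ is joined to that set at cost at most $4\cdot2^{-n}$. For each point reached in this way, keep one point of $3B$ that reaches it. Every point of $3B$ is joined to a kept point at cost at most $8\cdot2^{-n}$. This proves (B2).

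Let $\delta(x,y)$ be the smaller of $1$ and the infimum of the costs of paths from $x$ to $y$. This is a metric on $X$, and $\delta\ge\min\{1,d/r\}$. The preceding argument, applied to all of $X$, shows that $\delta$ is totally bounded. It is also complete, because paths with summable costs can be concatenated to a single path. Hence $(X,\delta)$ is compact, and $\delta$ induces the topology of $X$.

The connected set $3B$ is covered by the relatively open sets $\{x\in3B:\delta(x,z')<\frac12\}$, $z'\in Z(\frac12)$. A minimal chain of these sets from $x$ to $z$ has at most $\#Z(\frac12)$ members. So $x$ is joined to $z$ by at most $2\#Z(\frac12)$ consecutive paths of cost less than $\frac12$ with ends in $3B$. All of them lie in $4B$. This proves (B3).
\end{proof}

\section{Trees Induced by a Continuum}

Given a tree $T$ and a continuous map $\varphi:X\to\widehat T$, let $\Omega_v$ be the closed set of all $x$ such that $\varphi(x)$ lies within two edges of the vertex $v$.

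\begin{prop}\label{place}
Assume {\rm(G)} or {\rm(H)}, and suppose that every arc in $X$ is nowhere dense. There are a constant $C$ and an integer $M$, independent of $T$, such that the following holds for every tree $T$, after $d$ is multiplied by a suitable constant. There are a continuous surjection $\varphi:X\to\widehat T$ and points $x_v$ with $\varphi(x_v)=v$, with these properties.
\begin{enumerate}
\item[(a)] For each vertex $a\ne o$ there is a path $P_a$ from $x_{a^-}$ to $x_a$ such that $\varphi\circ P_a$ stays in $[a^-,a]$ and
\[
2^{|a|}\|P_a\|_p+L(\varphi\circ P_a)\le C.
\]
In case {\rm(G)}, $\varphi\circ P_a$ is monotone.
\item[(b)] For each vertex $v$ there are a tree $\Gamma_v$ and a continuous map $\Phi_v:\widehat\Gamma_v\to\Omega_v$ that sends the root to $x_v$. Its restriction $\alpha$ to any edge of level $n$ satisfies
\[
2^{|v|}\|\alpha\|_p+L(\varphi\circ\alpha)\le C2^{-n}.
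\]
In case {\rm(H)}, $\Gamma_v$ has at most $M^n$ vertices on level $n$.
\item[(c)] Every point of $X$ lies in some $\Phi_v(\partial\Gamma_v)$ or is the limit of the points $x_v$ along a ray of $T$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: the balls.} Let $\kappa_n$ be the number of vertices of $T$ of level at most $n$. We choose balls $B_v=B(x_v,r_v)$ with
\begin{equation}\label{rad}
r_v\le2^{-|v|-1}/\kappa_{|v|+2},
\end{equation}
together with functions $u_v$, costs $c_v$ and sets $Z_v(\eps)$ satisfying (B1)--(B3).

For the root take any $x_o$, with $r_o=10\diam X$ and $u_o\equiv1$. Then (B1)--(B3) hold once $C_0$ is increased; in case (H) we use \eqref{lower}. The constant $C_0$ is not affected by rescaling $d$, so we can rescale to obtain \eqref{rad} at the root.

Suppose that $B_v$ has been chosen and that, if $v\ne o$, so has an arc $P_v$. Join each point of $Z_v(\frac1{10})$ to $x_v$ as in (B3), and erase the loops. Let $E_v$ be the union of these paths, of $P_v$, and of $\{x_v\}$. It is closed and nowhere dense.

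We treat the children $a$ of $v$ one at a time. Take an open ball $O\subset\frac1{10}B_v$ centred at $x_v$ that misses $5B_b$ for all earlier children $b$. By Lemma \ref{balls}, choose $B_a$ so that $5B_a$ lies in $O$ and misses $E_v$ and the earlier arcs $P_b$. To obtain $P_a$, follow a segment from $x_v$ towards $x_a$ until it meets $3B_a$, continue as in (B3), and erase the loops. Then $P_a\subset O$. When the construction is complete, $P_a$ misses $5B_b$ for every sibling $b$ and every child $b$ of $a$.

\emph{Step 2: the map $\varphi$.} For $x\in X$, the vertices with $u_v(x)>0$ form a finite or infinite path from the root. All of them except the last have $u_v(x)=1$. Let $\varphi(x)$ be the point of the closure of this path at distance $\sum_{v\ne o}2^{-|v|}u_v(x)$ from the root. The partial sums over $|v|\le n$ define continuous maps that converge uniformly to $\varphi$. Since $x_v\in E_v$, we have $\varphi(x_v)=v$. The image of $\varphi$ is thus a continuum containing all vertices, so it is $\widehat T$.

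Along $P_a$, the point $\varphi$ lies on $[a^-,a]$ at relative position $u_a$. Now (a) follows from (B3) and \eqref{rad}.

\emph{Step 3: the regions to be covered.} Put
\[
Q_v=3B_v\setminus\tfrac12B_v,\qquad R_v=\tfrac12B_v\setminus\bigcup_{a^-=v}3B_a.
\]
For $x\in R_v$, follow a segment from $x$ towards $x_v$, and stop on first meeting $x_v$ or a ball $3B_a$ with $a^-=v$. Along this path $\varphi\equiv v$. It ends at $x_v$ or in $Q_a$, and we \emph{assign} $x$ to $v$ or to $a$ accordingly.

Let $X_v$ consist of $x_v$, the set $Q_v$, and all points assigned to $v$. If $v$ is the last vertex with $x\in3B_v$, then $x\in Q_v\cup R_v$. If there is no last one, $x$ is the limit of the $x_v$ along a ray. For (c), it is therefore enough to arrange that $X_v\subset\Phi_v(\partial\Gamma_v)$.

\emph{Step 4: covering numbers.} Fix $v$ and put $\kappa=\kappa_{|v|+1}$. Let $\delta_v(x,y)$ be the infimum of $2^{|v|}\|\alpha\|_p+L(\varphi\circ\alpha)$ over paths $\alpha$ in $\Omega_v$ from $x$ to $y$. Let $\eps\le\frac1{10}$. Below, $w$ stands for $v$ or $v^-$ (only $v$ if $v=o$). We make two observations.

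First, let $b$ be a child of $w$. A path that starts in $Q_b$ and has $c_b$-cost less than $\eps$ stays in $4B_b\setminus\frac1{10}B_b$. There $\varphi$ lies on $[w,b]$ at relative position $u_b$. Since $r_b\le2^{-|v|}$, we obtain
\begin{equation}\label{collar}
\delta_v(x,Z_b(\eps))<\eps\qquad(x\in Q_b).
\end{equation}
Note that $Q_o=\emptyset$. Second, $2^{|v|}r_w\le1/\kappa$ by \eqref{rad}. So the paths of Step 3 give
\begin{equation}\label{flat}
\delta_v(x,Q_v\cup\{x_v\})\le1/\kappa\qquad(x\in X_v).
\end{equation}
The paths in $E_v$ from $Z_v(\frac1{10})$ to $x_v$ lie in $4B_v$ and miss the balls of the children of $v$. Together with \eqref{collar} and \eqref{flat}, they show that
\begin{equation}\label{radius}
\delta_v(x,x_v)\le C_0+2\qquad(x\in X_v).
\end{equation}

We claim that $X_v$ is covered by finitely many $\delta_v$-balls of radius $2\eps$, and in case (H) by at most $1+C_0\eps^{-s-1}$ of them. If $\eps\ge1/\kappa$, then by \eqref{collar} and \eqref{flat} the centres $Z_v(\eps)\cup\{x_v\}$ suffice.

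Let $\eps<1/\kappa$, and let $x\in R_w$. By (B2) there is $z\in Z_w(\eps)$ with $d(x,z)<\eps r_w$. Follow a segment from $x$ to $z$, but stop if it meets $3B_b$ for a child $b$ of $w$. This path lies in $B_w$, and $\varphi\equiv w$ on it. Hence $x$ is within $\delta_v$-distance $\eps$ of $Z_w(\eps)$ or of some $Q_b$. By \eqref{collar}, it suffices to take as centres $x_v$ and the sets $Z_b(\eps)$, where $b$ runs over $v$, $v^-$ and their children. There are at most $\kappa<1/\eps$ such vertices. The claim follows, with a bound that does not depend on $T$.

\emph{Step 5: the trees $\Gamma_v$.} By \eqref{radius} and the claim, there are finite sets $\{x_v\}=V_0\subset V_1\subset\cdots\subset X_v$ such that
\[
\delta_v(x,V_n)<C_12^{-n}\qquad(x\in X_v),
\]
and in case (H) also $\#V_n\le M^n$. Here $C_1$ and $M$ depend only on $C_0$ and $s$. Let level $n$ of $\Gamma_v$ be a copy of $V_n$. Join each $x\in V_{n+1}$ to one point of $V_n$ at $\delta_v$-distance less than $C_12^{-n}$, and let $\Phi_v$ map this edge to a path that witnesses the inequality. The diameters of these paths decay geometrically with $n$, so $\Phi_v$ extends continuously to $\widehat\Gamma_v$. This gives (b). Every $x\in X_v$ is a limit of points of $V_n$ as $n\to\infty$. By compactness, $x\in\Phi_v(\partial\Gamma_v)$.
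\end{proof}

\section{Contractivity of the Systems}

By Proposition \ref{free} we may assume that every arc in $X$ is nowhere dense. Both proofs then use the same maps. For a suitable $N$, take $T$ from Proposition \ref{tree} and apply Proposition \ref{place}. We shall choose morphisms $\eta_v:U^v\to\Gamma_v$ that preserve the roots and extend to continuous maps sending $\partial U^v$ onto $\partial\Gamma_v$.

Define $G:T^+\to X$ to follow $P_a$ on the edge $[a^-,a]$ of $T$, and to equal $\Phi_v\circ\eta_v$ on $U^v$. We remain free to reparametrize $G$ on each edge. By (a) and (b) of Proposition \ref{place}, the part of $T^+$ below a vertex $v\in T$ has image of diameter $O(2^{-|v|})$. So $G$ extends continuously to the completion of $T^+$, and $G(\partial T^+)=X$ by (c). For $H_j$ as in Proposition \ref{tree}, the images of the maps
\[
g_j=G\circ H_j:\widehat T\to X
\]
therefore cover $X$. It remains to verify the hypotheses of Lemma \ref{crit} for $Y=\widehat T$ and $F_j=\varphi\circ G\circ H_j$.

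\begin{proof}[Proof of Theorem \ref{main1}]
If $X$ is the attractor of $q$ maps with Lipschitz constant $\lambda<1$, it is covered by $q^n$ continua of diameter at most $\lambda^n\diam X$. So (i) implies (ii), and (ii) implies (iii) by \cite{BT}.

Assume (iii). By Lemma \ref{pgeo} we are in case (H). Take $N=4M$; this is possible because $M$ does not depend on $T$. Let the $\eta_v$ be the level-preserving morphisms of Lemma \ref{kraft}. Below, $C'$ denotes constants that are independent of $m$.

An edge within two edges of $v$ has length at most $2^{1-|v|}$. So (a) and (b) show that, on each edge of $T^+$ of level $n$, both the $p$-variation of $G$ and the $\rho$-length of $\varphi\circ G$ are at most $C'2^{-n}$. If $\alpha$ is the path given by $G$ on this edge, parametrize it proportionally to
\[
t\longmapsto2^{-n}t+\|\alpha|_{[0,t]}\|_p^p+\operatorname{length}_\rho(\varphi\circ\alpha|_{[0,t]}).
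\]
This function is at most $C'2^{-n}$. By \eqref{omega}, for $y,y'$ on a common edge,
\begin{equation}\label{holder}
d(G(y),G(y'))\le C'\rho(y,y')^{1/p},\qquad
\rho(\varphi G(y),\varphi G(y'))\le C'\rho(y,y').
\end{equation}
The arc between arbitrary $y,y'\in T^+$ consists of at most two partial edges, and of at most two full edges of each level $n$ with $2^{-n}\le\rho(y,y')$. Summing a geometric series extends \eqref{holder} to $T^+$, and hence to its completion. The maps $H_j$ are $2^{-m}$-Lipschitz. For large $m$, Lemma \ref{crit}(a) applies.
\end{proof}

For a general Peano continuum the trees $\Gamma_v$ may grow arbitrarily fast, and \eqref{holder} is not available. We use a second metric on the tree, in which all edges have comparable length.

\begin{proof}[Proof of Theorem \ref{main2}]
Necessity of local connectedness is Hata's theorem \cite{H}. For the converse we are in case (G). Take $N=2$ and $m=3$.

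Subdivide each edge of $\Gamma_v$ into finitely many edges, so that $L(\varphi\circ\alpha)\le\frac14$ for the path $\alpha$ carried by each new edge. We keep the name $\Gamma_v$ and define $\eta_v$ as follows, starting from the roots. Suppose that a vertex $y$ has been sent to a vertex $z$ with $k$ children. Send the descendants of $y$ in the next $k-1$ generations to $z$ as well, send the $2^k$ descendants in the $k$-th generation onto the children of $z$, and repeat from each of these. Every vertex has finitely many preimages, so $\eta_v$ extends as required.

Give an edge of level $n$ the length $1+2^{-n}$ in $T$, and the length $1+2^{1-n}$ in $T^+$. Denote both path metrics by $\ell$. They are not defined on the boundaries. Each $H_j:T\to T^+$ is $1$-Lipschitz for $\ell$.

By (a), $\varphi\circ G$ maps each edge of $T\subset T^+$ monotonically onto the same edge of $T$, which is strictly shorter. It maps each edge of $U^v$ to a path of $\ell$-length at most $\frac38$. So we can parametrize $G$ in such a way that $\varphi\circ G:T^+\to T$ is $1$-Lipschitz for $\ell$, and $\frac12$-Lipschitz on each $U^v$. In particular, $F_j$ maps $T$ into $T$ and does not increase $\ell$.

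For a continuum $K$ in a completed tree, let $\dep K$ be the supremum of the integers $n$ such that $K$ is contained in the completed subtree below some vertex of level $n$. If $\dep K=\infty$, then $K$ is a point. For a continuum $K\subset\widehat T$ and an index $j$, there are two possibilities.

(1) \emph{$H_j(K)$ lies in the closure of some $U^v$.} Then $F_j(K)\subset\varphi(\Omega_v)\subset T$, so $\diam_\ell F_j(K)\le6$. If moreover $K\subset T$, then $\diam_\ell F_j(K)\le\frac12\diam_\ell K$.

(2) \emph{Otherwise,} being connected, $H_j(K)$ contains $v$ whenever it meets the closure of $U^v$. For such $v$ we have $|v|\ge\dep H_j(K)\ge\dep K+3$. Now $\varphi\circ G$ maps each edge of $T$ into itself, fixes the vertices and boundary points of $T$, and maps the closure of $U^v$ to within two edges of $v$. So the continuum $F_j(K)$ contains no vertex of level at most $\dep K$, and no interior point of an edge of level at most $\dep K+1$. Hence $\dep F_j(K)\ge\dep K+1$.

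Given a sequence $(j_n)$, put
\[
K_i=\bigcap_{n>i}F_{j_{i+1}}\circ\cdots\circ F_{j_n}(\widehat T)\qquad(i\ge0).
\]
These sets are continua, and $K_{i-1}=F_{j_i}(K_i)$ by compactness.

Suppose that (1) holds for the pair $(K_i,j_i)$ for infinitely many $i$, say $i_1<i_2<\cdots$. For each $k$, the set $K_{i_k-1}$ lies in $T$ and has $\ell$-diameter at most $6$. On the way to $K_0$ this diameter never increases, and it is halved at least $k-1$ times. Since $k$ is arbitrary, $K_0$ is a point.

In the remaining case, (2) holds for all $i>i_0$. Then $\dep K_{i_0}\ge k$ for every $k$. So $K_{i_0}$ is a point, and so is $K_0$. Lemma \ref{crit}(b) completes the proof.
\end{proof}

\noindent\textbf{Example.} Let $X$ be the boundary of a one-ended hyperbolic group, with a visual metric. It is doubling \cite{BS}, and any two of its points lie in a connected set whose diameter is comparable to their distance \cite{BK}. Hence it satisfies condition (ii) of Theorem \ref{main1}, and it is homeomorphic to the attractor of an IFS of contractions. This is a counterpart of the results of \cite{Ka,LW,W}, where attractors are shown to be hyperbolic boundaries. Since balls in a geodesic space are connected, the same conclusion holds for every compact geodesic space of finite upper box dimension.

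\medskip

The proofs use many maps and an abstract metric. They leave the following questions open.

\smallskip
\noindent\textbf{Question 1:} Do three weak contractions suffice for every Peano continuum?

\smallskip
\noindent\textbf{Question 2:} Is every H\"older curve homeomorphic to the attractor of an IFS of contractions of some Euclidean space?

\end{document}
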